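# Closures of isoperiodic leaves in all strata and all invariant subvarieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue of Ratner's orbit closure theorem for the isoperiodic foliation. It applies to every leaf of every stratum of holomorphic 1-forms, and of every $GL_2^+(\mathbb R)$-orbit closure. Each leaf closure is a properly immersed real-analytic suborbifold of one of three explicit types. This answers two questions of Winsor. We also extend Ygouf's dichotomy between closed leaves and ergodicity from rank one to arbitrary rank.

## 1. Introduction

Let $\mathcal H$ be a stratum of holomorphic 1-forms of genus at least 2, and let $G=GL_2^+(\mathbb R)$. An *invariant subvariety* is a $G$-orbit closure in $\mathcal H$. Components of strata are examples. An invariant subvariety may cross itself, so we work on its normalization $M$, which is properly immersed in $\mathcal H$. Write $M_1$ for the area-one locus, and call $x\in M$ *generic* if $Gx$ is dense in $M$.

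The *isoperiodic leaf* $L_x$ consists of the surfaces reached from $x$ by paths in $M$ with constant absolute periods. Relative periods give it a flat volume.

Let $A(x)\subset\mathbb C$ be the closure of the group of absolute periods. It is a lattice, a copy of $\mathbb R\times\mathbb Z$, or $\mathbb C$. For such a group $A$, the set
$$M_1^A=\{y\in M_1:\ A(y)\subset A\}$$
is a closed real-analytic suborbifold and a union of leaves.

### Previous results

* **Principal strata.** Calsamiglia, Deroin and Francaviglia [CDF] classified leaf closures, building on McMullen [Mc] and Kapovich [Ka]. Ergodicity was also proved by Hamenstädt [Ha].
* **Other strata.** Dense leaves were found in [HW, Y1, Wi2], and ergodicity was proved in [Wi1, CW]. The strongest classification is due to Winsor [Wi3]. It covers connected strata and the nonhyperelliptic component of $\mathcal H(g-1,g-1)$ for $g$ even, outside a proper subvariety. The remaining components are deferred there to later work.
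* **Other invariant subvarieties.** In rank one, Ygouf [Y2] proved that either all leaves are closed, or all are dense and the foliation is ergodic. In any rank, Chaika and Weiss [CW] showed that a real Rel flow is either mixing or tangent to a subfoliation with closed leaves. Their proof uses an extension of [EM] to products of strata, and it does not describe individual non-closed leaves.

Winsor [Wi1, Questions 1.7 and 1.8] asked whether every leaf closure in a stratum is a properly immersed real-analytic suborbifold. He also asked whether a non-closed leaf $L$ with dense periods satisfies $\overline L=\overline{SL_2(\mathbb R)L}$.

### New results

**Theorem A.** *Every invariant subvariety $M$ satisfies exactly one of the following.*

* **(a)** *All isoperiodic leaves are closed and have finite volume.*
* **(b)** *The isoperiodic foliation of $M_1$ is ergodic. For every generic $x\in M_1$, the group $A(x)$ is not discrete, and $\overline{L_x}$ is the connected component of $M_1^{A(x)}$ containing $x$.*

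**Theorem B.** *Let $L$ be any area-one isoperiodic leaf of a stratum or of an invariant subvariety, and let $A$ be the closure of its period group. Then $\overline{GL}$ is an invariant subvariety $N$, and one of the following holds in $\mathcal H$.*

1. *$L$ is closed and has finite volume.*
2. *$A\cong\mathbb R\times\mathbb Z$, and $\overline L$ is the image of a component of $N_1^A$.*
3. *$A=\mathbb C$, and $\overline L=\overline{SL_2(\mathbb R)L}$ is the image of $N_1$.*

Thus both of Winsor's questions have a positive answer. His theorem also extends to the spin and hyperelliptic components.

**Corollary C.** *Let $M$ be any component of a stratum of genus at least 3 with at least two zeros. For $x\in M_1$ outside a finite union of proper invariant subvarieties, $\overline{L_x}$ is a component of $M_1^{A(x)}$.*

We do not classify the invariant subvarieties $N$ themselves.

### Method

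The aim is to realize a large abelian group of multitwists as holonomy of the foliation. Twists were used to find dense leaves in [HW, Y1]. Winsor [Wi3] used the twist group of an isotropic subspace of rank three, together with a bootstrap argument. Sections 6 and 8 use these ideas.

In a general $M$ there are no explicit surfaces on which to find such twists. Our main new ingredient is an existence proof for them (Sections 4 and 5). If there were too few twists, the finite part of the period matrix at infinity would have symmetries that contradict a positivity property.

## 2. Conventions and quoted results

We label zeros and treat orbifolds as manifolds. Both are harmless after passing to finite covers.

Let $\Sigma$ be the underlying surface and $\Sigma_0$ its set of zeros. Then $M=\widetilde M/\Gamma$. Here $\widetilde M$ is a component of the set of marked surfaces with periods in $T_{\mathbb C}$, for a subspace $T\subset H^1(\Sigma,\Sigma_0;\mathbb R)$, and $\Gamma$ is its stabilizer in the mapping class group.

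Let $p:T\to H^1(\Sigma;\mathbb R)$ be the natural map, with image $W$ and kernel $R$. Write $p(x)\in W_{\mathbb C}$ for the absolute class of $x\in\widetilde M$. The leaves of $\widetilde M$ are the components of the fibres of the submersion $x\mapsto p(x)$.

For an oriented closed curve $\gamma\subset\Sigma\setminus\Sigma_0$, let $\gamma^*\in H^1(\Sigma,\Sigma_0;\mathbb Z)$ be its dual class. Define $a_\gamma\in W$ by $\langle\xi,a_\gamma\rangle=\xi(\gamma)$ for $\xi\in W$. It is the symplectic projection of $\gamma^*$ to $W$. We identify $\operatorname{Sym}^2W$ with $\mathfrak{sp}(W)$ by $a^2(\xi)=\langle\xi,a\rangle a$.

**(F1)** [EM, EMM, Fi1, Wr1] Orbit closures have the form above, are algebraic, and are countable in number. So the non-generic points of $\widetilde M$ form a countable union of proper submanifolds $\widetilde N$ of the same kind. The group $SL_2(\mathbb R)$ acts ergodically on $M_1$.

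**(F2)** [AEM, Wr1, Fi2] The space $W$ is symplectic, of dimension $2r$, where $r$ is the *rank*. Its field of definition $k$ is a totally real number field. The conjugates $W^\iota$, for $\iota:k\to\mathbb R$, are pairwise orthogonal real sub-Hodge structures of $H^1$ at every point of $\widetilde M$. We write $\iota=1$ for the given embedding.

**(F3)** [Fi3, Corollary 1.7] The group $\Gamma$ is Zariski dense in each $Sp(W^\iota)$.

It is then Zariski dense in $Sp(W)\times Sp(W^\iota)$ for $\iota\ne1$. Otherwise, by Goursat's lemma, the two representations would be conjugate up to sign on a subgroup of finite index. This contradicts the simplicity of the top Lyapunov exponent on $H^1$ [Fo].

**(F4)** [Wr2] Fix $x\in\widetilde M$ and a line $\ell\subset W$. The cylinders of $x$ whose core curves satisfy $a_\gamma\in\ell$ are parallel. If they are oriented coherently and have heights $h_\gamma$, then $\sum h_\gamma\gamma^*\in T$. Moreover, on some $x$ the classes $a_\gamma$ of the horizontal cylinders span a Lagrangian subspace of $W$.

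We also use two standard facts about complex algebraic varieties.

* *Generic triviality* [Ve]. A morphism is topologically locally trivial over a dense Zariski open set, compatibly with finitely many given subvarieties.
* *Liouville's theorem.* A pluriharmonic function on a smooth quasi-projective variety is locally constant if it is bounded on one side.

## 3. Systems of cylinders

For a multicurve $\sigma$ put
$$T_\sigma=T\cap\operatorname{span}\{\gamma^*:\gamma\in\sigma\},\qquad N_\sigma=\Big\{m\in\mathbb R^\sigma:\ \sum_\gamma m_\gamma\,\xi(\gamma)\gamma^*\in T\ \text{ for all }\xi\in T\Big\}.$$
Suppose $N_\sigma$ contains a vector with positive entries. A *system* with multicurve $\sigma$ is a component $U$ of the open subset of $\widetilde M$ on which every $\gamma\in\sigma$ is the core curve of a cylinder. The multicurve is part of the data. The cylinders need not be parallel.

The *lines* of $U$ are the lines $\mathbb Ra_\gamma$. Let $\sigma_\ell\subset\sigma$ consist of the curves with line $\ell$, and let $c_\gamma$ be the period of $\gamma$. A system $(\sigma',U')$ *refines* $(\sigma,U)$ if $\sigma\subset\sigma'$ and $U'\subset U$.

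By (F4), the horizontal cylinders of a surface form a system, its *horizontal system*. Their vector of moduli lies in $N_\sigma$.

The next two lemmas are essentially known; compare [AW, BDG].

**Lemma 1.** *Let $U$ be a system.*

* (a) *The span of the $a_\gamma$ is isotropic and equals $p(T_\sigma)$.*
* (b) *The space $N_\sigma=\bigoplus_\ell N_{\sigma_\ell}$ is defined over $\mathbb Q$. At every point of $U$,*
$$T_\sigma\otimes\mathbb C=\Big\{\sum s_\gamma c_\gamma\gamma^*:\ s\in N_\sigma\otimes\mathbb C\Big\}.$$

*Proof.* (a) Take a positive $m\in N_\sigma$. For $\xi\in W$, the space $p(T_\sigma)$ contains $\sum m_\gamma\langle\xi,a_\gamma\rangle a_\gamma$. By positivity these vectors span the same space as the $a_\gamma$. The reverse inclusion follows by projecting to $W$. The space $p(T_\sigma)$ is isotropic because the curves are disjoint.

(b) Fix a line $\ell$ of $U$. At any point of $U$, the vector in (F4) projects into $\ell$, so by (a) it vanishes on each $\gamma\in\sigma$. The intersections of $\gamma$ with the cylinders in (F4) all have the same sign, so there are none. Hence deforming the cylinders of $\sigma$ does not affect any other cylinder with line $\ell$.

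Choose $x\in U$ with $\sigma_\ell$ horizontal, and a small $\xi=\sum\xi_\gamma\gamma^*\in T_\sigma$. Subtracting the vectors (F4) at $x+i\xi$ and at $x$ gives $\sum_{\sigma_\ell}\xi_\gamma\gamma^*\in T$. So $T_\sigma=\bigoplus T_{\sigma_\ell}$. On $\sigma_\ell$, the period vector of any class in $T$ is proportional to $(c_\gamma)$. This gives both formulas in (b).

Finally, take $x$ generic. Twisting $x$ by $N_\sigma$ stays in the orbit closure, hence so does twisting by the closure of $N_\sigma$ in $(\mathbb R/\mathbb Z)^\sigma$. So $N_\sigma$ is rational. ∎

By (b), we may *coarsen* a system by keeping only some of its lines. Also, the multitwist with exponents $m\in N_\sigma\cap\mathbb Z^\sigma$ lies in $\Gamma$ and acts on $W$ as $1+\sum m_\gamma a_\gamma^2$. Define the *twist group*
$$S(U)=\Big\{\sum m_\gamma a_\gamma^2:\ m\in N_\sigma\cap\mathbb Z^\sigma\Big\}.$$
It contains a nonzero element of $\operatorname{Sym}^2\ell$ for each line $\ell$ of $U$, and it grows under refinement.

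For $x\in U$, let $\kappa(x)$ be the marked stable differential obtained by making the cylinders of $\sigma$ infinitely long. Put $Y=\kappa(U)$. Let $s_\gamma c_\gamma$ be the period of an arc joining zeros across the cylinder $\gamma$. Let $\Gamma_U\subset\Gamma$ be the subgroup preserving $U$ and each oriented curve of $\sigma$.

**Lemma 2.**

* (a) *$Y$ is a complex manifold with period coordinates in $(T/T_\sigma)_{\mathbb C}$. The map $\kappa$ is a submersion with convex fibres, of the form $\{s\in s_0+N_\sigma\otimes\mathbb C:\text{ all heights are positive}\}$.*
* (b) *There are finitely many systems modulo $\Gamma$. Each $Y/\Gamma_U$ is an irreducible quasi-projective variety, finite over a product of meromorphic strata.*

*Proof.* (a) In period coordinates, $\kappa$ is the quotient by the span of the $\gamma^*$. A stable differential with periods in the image of $T_{\mathbb C}$ can be glued back to a surface with periods in $T_{\mathbb C}$. Indeed, adding to $s$ a large multiple of $im$, with $m\in N_\sigma$ positive, makes all heights positive. Lemma 1 describes the fibres.

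(b) Add to $\mathcal H$ the stable differentials with the same zero orders and a nonzero residue at each node. This gives an algebraic partial compactification $\overline{\mathcal H}$, with local coordinates $\kappa(x)$ and $t_\gamma=e^{2\pi is_\gamma}$ [BCGGM]. Let $\overline M$ be the normalization of the closure of the image of $M$.

Every system determines boundary points of $\overline M$. Conversely, take a holomorphic disc centred at a boundary point and otherwise contained in $M$. Its monodromy is the multitwist with exponents $\operatorname{ord}t_\gamma>0$. This multitwist preserves $T$, so $N_\sigma$ contains a positive vector. Thus the point comes from a system, unique up to $\Gamma$.

By (a), the corresponding local branch of $M$ fibres over an open set of $Y$ with connected fibres. So the components of the boundary strata of $\overline M$ correspond to the $\Gamma$-orbits of systems. After labelling the nodes and their branches, they are the spaces $Y/\Gamma_U$. They are algebraic and finite in number. ∎

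### Fixing a Lagrangian

By (F4), some system spans a Lagrangian $\Lambda\subset W$, defined over $k$. Fix $\Lambda$. **From now on, all systems span $\Lambda$.** By Lemma 1(a), so do their refinements.

Let $\Gamma_\Lambda$ be the pointwise stabilizer of $\Lambda$. Let $\mathcal G$ be the graph whose vertices are the systems modulo $\Gamma_\Lambda$, with edges given by refinement.

Define $w(x)\in\Lambda_{\mathbb C}^*$ by $w(x)(a)=\langle p(x),a\rangle$. It records the residues of $\kappa(x)$, and it is a submersion on each $U$ and each $Y$. We write $U_w$ and $Y_w$ for its fibres.

A cycle $\beta$ that has zero intersection with every curve of $\sigma$ satisfies $a_\beta\in\Lambda^\perp=\Lambda$. So if $w$ is real, the imaginary part of the 1-form is exact off $\sigma$. Every $x\in U_w$ is therefore horizontally periodic, and its horizontal system refines $U$.

**Lemma 3.** *Let $U'$ refine $U$. For $w$ outside a proper algebraic subset of $\Lambda_{\mathbb C}^*$, the set $U'_w$ is nonempty and every component of $U_w$ meets $\Gamma_UU'$.*

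*Proof.* Partially compactify $Y/\Gamma_U$ as in Lemma 2. The points obtained from $U'$ by making all its cylinders infinite form a component $Y''$ of a boundary stratum. The points of $Y/\Gamma_U$ near $Y''$ come from $U'$.

The algebraic map $w$ is dominant on $Y''$. Restrict to a Zariski open set of $w$ over which it is locally trivial, compatibly with $Y/\Gamma_U$ and $Y''$. In $Y/\Gamma_U$, consider the union of those fibre components whose closure meets $Y''$. This set is open and closed. It is nonempty, because stretching cylinders preserves $w$. By irreducibility it is everything. The fibres of $\kappa$ are connected, so the lemma follows. ∎

Choose a countable field containing $k$ over which all the exceptional sets in Lemma 3 are defined. Call $w$ *typical* if it is real and its coordinates in a $k$-basis are algebraically independent over this field. Almost every real $w$ is typical, and a typical $w$ vanishes on no nonzero vector of $\Lambda_k$.

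For a connected subgraph $\mathcal L\subset\mathcal G$, let $\mathcal U(\mathcal L)\subset\widetilde M$ be the union of all systems representing its vertices. Applying Lemma 3 along a path in $\mathcal L$ gives:

> **(∗)** For typical $w$, each component of $\mathcal U(\mathcal L)_w$ meets a representative of every vertex of $\mathcal L$.

## 4. The period matrix at infinity

Put
$$E=\operatorname{Sym}^2\Lambda_k\otimes_{\mathbb Q}\mathbb R=\bigoplus_\iota\operatorname{Sym}^2\Lambda^\iota.$$
We view elements of $\operatorname{Sym}^2\Lambda$ both as quadratic forms on $\Lambda^*$ and as maps $\Lambda^*\to\Lambda$. For a subgroup $S\subset\operatorname{Sym}^2\Lambda_k$, write $S_{\mathbb R}$ and $S_{\mathbb C}$ for its spans in $E$ and $E_{\mathbb C}$.

Each $g\in\Gamma_\Lambda$ acts as $1+Z_g$ with $Z_g\in\operatorname{Sym}^2\Lambda_k$. By integrality, the $Z_g$ form a discrete subgroup of $E$.

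Split $W=\Lambda^*\oplus\Lambda$ into Lagrangians over $k$. By (F2), the holomorphic classes in $W^\iota_{\mathbb C}$ have the form $\eta_\lambda=\lambda+\Omega^\iota\lambda$. This defines a holomorphic map $\Omega:\widetilde M\to E_{\mathbb C}$, with $\Omega(gx)=\Omega(x)+Z_g$ for $g\in\Gamma_\Lambda$. For real $\lambda$, the number $\operatorname{Im}\Omega^\iota(\lambda)$ is the squared Hodge norm of $\operatorname{Re}\eta_\lambda$.

Consider a plumbing chart at a stable curve whose vanishing cycles $\delta$ include the curves of a system. Let $t_\delta$ be the smoothing parameters. Choose $A$-cycles $A_i$ whose span contains the $\delta$, and let $\theta_i$ be the normalized differentials. Then $\eta_\lambda=\sum\lambda(a^\iota_{A_i})\theta_i$. The classical expansion of the period matrix [Fay, Chapter III] therefore gives
$$\Omega=\sum_\delta\frac{\log t_\delta}{2\pi i}\,a_\delta^2+(\text{a holomorphic function on the chart}).\tag{1}$$

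Fix a system $U$ and $y\in Y$. Let $x\in\kappa^{-1}(y)$ tend to infinity, meaning that all heights in $\sigma$ do. By (1) and Lemma 2(a), $\Omega(x)$ converges modulo $S(U)_{\mathbb C}$. The limit $\Omega_U(y)$ is holomorphic in $y$.

If $w(y)$ is real, (1) also shows that the *defect*
$$\Delta(y)=\lim_x\Big(\operatorname{Im}\Omega(x)-\sum_\gamma\operatorname{Mod}(\gamma)\,a_\gamma^2\Big)\in E\tag{2}$$
exists. The sum runs over **all** horizontal cylinders of $x$.

**Lemma 4.** *Let $y\in Y$, with $w=w(y)$ real.*

* (a) *$\Delta^1(y)$ is positive semidefinite with kernel exactly $\mathbb Rw$. For $\iota\neq1$, the form $\Delta^\iota(y)$ is positive definite.*
* (b) *There are a constant $C$ and a finite set $\mathcal V\subset\Lambda_k\setminus\{0\}$, depending only on $U$, such that*
$$\|\Delta(y)\|\le C\Big(1+\sum_{e\in\mathcal V}\log^+\frac{\|w\|}{|w(e)|}\Big).$$

*Proof.* (a) Let $\omega$ be the 1-form of $x$. For real $\lambda$, put $\alpha=\operatorname{Re}\eta_\lambda$ and $\mu_\gamma=\lambda(a^\iota_\gamma)/c_\gamma$. On the cylinder $C_\gamma$, the form $\alpha-\mu_\gamma\operatorname{Re}\omega$ has zero period, so it is orthogonal to $\operatorname{Re}\omega$. The expression inside the limit (2), evaluated at $\lambda$, therefore equals
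$$\sum_\gamma\|\alpha-\mu_\gamma\operatorname{Re}\omega\|^2_{L^2(C_\gamma)}\ \ge 0.$$
It vanishes for $\iota=1$ and $\lambda=w$.

Suppose the $\mu_\gamma$ are not all equal. Since $\Sigma$ is connected, two cylinders with different values share a saddle connection. Take a small flat disc straddling it, independent of $x$. On this disc the discontinuous form $\mu_\gamma\operatorname{Re}\omega$ has positive $L^2$-distance from the closed subspace of harmonic forms. Hence $\Delta^\iota(y)(\lambda)>0$.

Now suppose all $\mu_\gamma$ equal $\mu$. If $\iota=1$, then $\lambda=\mu w$. If $\iota\ne1$, the Hodge product of $\alpha$ and $\operatorname{Re}\omega$ is $\mu$ times the area, and it vanishes by (F2). So $\lambda=0$.

(b) Normalize $\|w\|=1$. Take a normal compactification of $Y/\Gamma_U$ on which the map to the moduli space of stable pointed curves extends. Cover it by finitely many open sets, each meeting $Y/\Gamma_U$ in a connected set and mapping into a compact part of a plumbing chart. On each of these sets the classes $a_\delta$ and $a_{A_i}$ are constant, because $\Gamma_U$ fixes $\Lambda$. Let $\mathcal V$ consist of the nonzero $a_\delta$ that occur.

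In such a chart, the forms $\omega=\sum w(a_{A_i})\theta_i$ are a bounded family of stable differentials. On the annulus $zz'=t_\delta$ we have
$$\omega=\Big(\frac{w(a_\delta)}{2\pi i}+O(|z|)+O(|z'|)\Big)\frac{dz}{z}.$$
For a small fixed $\epsilon$, the region $|z|,|z'|<\epsilon|w(a_\delta)|$ therefore contains a horizontal flat cylinder, and
$$\operatorname{Mod}(\delta)\ge\frac1{2\pi}\log\frac1{|t_\delta|}-C\Big(1+\log^+\frac1{|w(a_\delta)|}\Big).$$
If the region is too small to contain a cylinder, the inequality holds with $\operatorname{Mod}(\delta)=0$. Together with (1), this bounds each form $\Delta^\iota(y)$ from above. Part (a) bounds it from below. ∎

For a subgraph $\mathcal L$, let $S(\mathcal L)$ be the group generated by the twist groups of its vertices. It is discrete in $E$, hence finitely generated.

**Lemma 5.** *Let $\mathcal L\subset\mathcal G$ be connected and closed under refinement. Put $S=S(\mathcal L)$, let $U\in\mathcal L$, and let $w$ be typical.*

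* (a) *The functions $\Omega_U\circ\kappa$ patch to a locally constant map $\Omega^\infty:\mathcal U(\mathcal L)_w\to E_{\mathbb C}/S_{\mathbb C}$. Its imaginary part is $\Delta\circ\kappa$ modulo $S_{\mathbb R}$.*
* (b) *Let $q$ be a quadratic form on $\Lambda$ that vanishes on the lines of $U$ and is nonnegative on the lines of all refinements of $U$. Then $q$ vanishes on all these lines.*
* (c) *Let $g\in\Gamma$ preserve $\Lambda$ and $\mathcal L$, and act unipotently on $\Lambda$. Then $g\Delta(y)\equiv\Delta(y)\bmod S_{\mathbb R}$ for all $y\in Y_w$.*

*Proof.* (a) The sum in (2) lies in $S_{\mathbb R}$, because the horizontal system belongs to $\mathcal L$. So $\operatorname{Im}\Omega_U\equiv\Delta$ on $Y_w$. This function is pluriharmonic and $\Gamma_U$-invariant, and it is bounded by Lemma 4(b). By Liouville's theorem it is locally constant. Hence so is $\Omega_U$ modulo $S_{\mathbb C}$.

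Suppose $U'$ refines $U$ and $x\in U'_w$. Stretch all cylinders of $U'$. Along this ray, $\Omega_U\circ\kappa$ is constant modulo $S_{\mathbb C}$, and by (1) it tends to the value defined by $U'$. So the two values agree. Any two systems containing $x$ are refined by its horizontal system, so the functions patch.

(b) Regard $q$ as a linear form on $\operatorname{Sym}^2\Lambda$. It vanishes on $S(U)$, so
$$q(\operatorname{Im}\Omega^1_U)=q(\Delta^1)+\sum_{\gamma\notin\sigma}\operatorname{Mod}(\gamma)\,q(a_\gamma)$$
is a well-defined pluriharmonic function on $Y_w/\Gamma_U$. It is bounded below, hence locally constant. If $q$ were positive on a line of a refinement $U'$, stretching the cylinders of a point of $U'_w$ would send this function to infinity.

(c) Apply (∗) to the vertex $g^nU$, use (a), and translate back to $U$. This gives $y_n\in Y$ with
$$w(y_n)=w\circ g^n,\qquad\Delta(y_n)\equiv g^{-n}\Delta(y)\bmod S_{\mathbb R}.$$
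For $e\in\mathcal V$, the function $n\mapsto w(g^ne)$ is a polynomial with no integer zero. So Lemma 4(b) gives $\Delta(y_n)=O(\log n)$. But $g^{-n}\Delta(y)$ is a polynomial in $n$. It must therefore be constant modulo $S_{\mathbb R}$. ∎

## 5. Finding enough twists

Let $\tau$ be a set of $r-1$ independent lines of a system $U$. Consider the subgraph of $\mathcal G$ formed by the systems whose lines include $\tau$. Its component $\mathcal L$ containing $U$ is the *link* of $\tau$ through $U$. It is closed under refinement.

Choose $\phi\in\Lambda_k^*$ whose kernel $\Lambda'$ is spanned by $\tau$. Let $B$ be the set of points where lines of systems in $\mathcal L$ meet the affine hyperplane $\{\phi=1\}$. Let $\Pi$ be the linear span of $B$.

Call the link *discrete* if $S(\mathcal L)$ is discrete in the single factor $\operatorname{Sym}^2\Lambda$ of $E$. Equivalently, $S(\mathcal L)_{\mathbb R}$ injects into that factor. When $k=\mathbb Q$, every link is discrete.

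Let $P\subset\Gamma$ be the subgroup that preserves $\Lambda$ and $\mathcal L$ and acts trivially on $\Lambda'$ and $\Lambda/\Lambda'$. It acts on $\Lambda$ by transvections $a\mapsto a+\phi(a)d$, where $d$ ranges over a subgroup $D\subset\Lambda'$.

**Lemma 6.** *Let $\mathcal L$ be a discrete link. Then $P$ has finitely many orbits on its vertices, and $B\subset b+\operatorname{span}D$ for every $b\in B$. The span of $S(\mathcal L)$ in $\operatorname{Sym}^2\Lambda$ contains $\operatorname{Sym}^2\Pi$.*

*Proof.* Put $S=S(\mathcal L)$. By Lemma 2(b), the group $P'$ preserving $\Lambda$, $\mathcal L$ and each line of $\tau$ has finitely many orbits on $\mathcal L$.

An element $g\in P'$ preserves the nonzero discrete group $S\cap\operatorname{Sym}^2\ell$ for each $\ell\in\tau$. So it acts on $\ell$ by $\pm1$. Suppose it acts on $\Lambda/\Lambda'$ by a scalar of modulus less than 1. Take $Z\in S$ with $Z(\phi)\neq0$. Then the sequence $g^{2n}Z\in S$ converges without becoming constant, which is impossible. Applying this also to $g^{-1}$, the scalar is $\pm1$. Hence $P$ has finite index in $P'$, and $B$ is a finite union of $D$-orbits.

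Let $\psi\in\Lambda^*$ vanish on $D$. It takes finitely many values on $B$. Subtract a multiple of $\phi$ so that the least value is 0, and suppose some value is positive. Adjacent systems share a point of $B$, so some system in $\mathcal L$ has points $b,b'\in B$ with $\psi(b)=0<\psi(b')$. Coarsen it to the lines $\tau\cup\{\mathbb Rb\}$. Then $q=\phi\psi$ contradicts Lemma 5(b). So $\psi$ is constant on $B$, which proves $B\subset b+\operatorname{span}D$.

Finally, $S$ contains a nonzero multiple of $(b+d)^2$ for every $d\in D$, and these elements span $\operatorname{Sym}^2\Pi$. ∎

**Proposition 7.** *At least one of the following holds.*

* **(I)** *Some link is not discrete.*
* **(II)** *Some discrete link has $\dim\Pi\ge3$.*
* **(III)** *$r=2$, $k=\mathbb Q$, and some system has three lines.*
* **(IV)** *All links are discrete, and every system has exactly $r$ lines.*

*Proof.* Assume that (I), (II) and (IV) fail. Then every link is discrete with $\dim\Pi\le2$. After coarsening, some system $U$ has exactly $r+1$ lines $\ell_0,\dots,\ell_r$, of which $\ell_1,\dots,\ell_r$ are independent.

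Let $\phi_1,\dots,\phi_r$ be corresponding coordinates on $\Lambda$, ordered so that $\phi_1$ and $\phi_2$ are nonzero on $\ell_0$. Let $U_0$ be the coarsening that omits $\ell_0$. For $i=1,2$, let $\mathcal L_i$ be the link of $\{\ell_1,\dots,\ell_r\}\setminus\{\ell_i\}$ through $U$. Its space $\Pi_i$ must be $\ell_0+\ell_i$.

*Step 1: $\ell_0\subset\ell_1+\ell_2$.* Every refinement of $U_0$ lies in both links. So any of its lines on which $\phi_1\phi_2\ne0$ lies in $\Pi_1\cap\Pi_2$. If $\ell_0\not\subset\ell_1+\ell_2$, this intersection is $\ell_0$. Then one of the forms $\pm\phi_1\phi_2$ contradicts Lemma 5(b) for $U_0$.

Put $\Lambda_0=\ell_1+\ell_2=\Pi_1=\Pi_2$ and $\Lambda_1=\ell_3+\dots+\ell_r$. Lemma 6 gives nontrivial transvections $g_i$ preserving $\mathcal L_i$. Both preserve $\Lambda_0$ and fix $\Lambda_1$ pointwise. In $\Lambda_0$, the fixed line of $g_1$ is $\ell_2$ and that of $g_2$ is $\ell_1$.

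*Step 2: every line of $\mathcal L_1$ or $\mathcal L_2$ lies in $\Lambda_0$ or in $\Lambda_1$.* By symmetry, consider a line $\ell\not\subset\Lambda_1$ of a system $U'\in\mathcal L_1$. If $\phi_1\neq0$ on $\ell$, then $\ell\subset\Pi_1=\Lambda_0$. So suppose $\ell\subset\ell_2+\Lambda_1$.

Choose a line $\ell'\subset\Lambda_0$ of $U'$ on which $\phi_1\ne0$. Follow a path in $\mathcal L_1$ from $U'$ to $U$. Stop at the first system having a line $\ell''\ne\ell'$ on which $\phi_1\ne0$. It exists because $U$ has two lines on which $\phi_1\neq 0$. Every system up to and including this one has the line $\ell'$.

Hence the link of $\{\ell',\ell_3,\dots,\ell_r\}$ through $U'$ has a space $\Pi$ containing $\ell_2$, $\ell''$ and $\ell$. Its dimension is at most 2, so $\ell\subset\ell_2+\ell''=\Lambda_0$.

*Step 3: $r=2$.* Take $y\in Y_w$ with $w$ typical, and decompose
$$\operatorname{Sym}^2\Lambda=\operatorname{Sym}^2\Lambda_0\oplus(\Lambda_0\otimes\Lambda_1)\oplus\operatorname{Sym}^2\Lambda_1.$$
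By Step 2, the groups $S(\mathcal L_i)$ have zero middle component. By Lemma 5(c), the middle component of $\Delta^1(y)$ is fixed by $g_1$ and $g_2$, so it vanishes.

Thus $\Delta^1(y)$ is block diagonal, and its kernel contains both components of $w$. If $r\ge3$, both components are nonzero, contradicting Lemma 4(a).

*Step 4: $k=\mathbb Q$.* The group $S(U)$ spans the three-dimensional space $\operatorname{Sym}^2\Lambda$. By discreteness, $S(\mathcal L_1)_{\mathbb R}$ and $S(\mathcal L_2)_{\mathbb R}$ both equal $S(U)_{\mathbb R}$, which maps isomorphically to $\operatorname{Sym}^2\Lambda$.

The group $\langle g_1,g_2\rangle$ is Zariski dense in each $SL(\Lambda^\iota)$. So it has no nonzero fixed vector in $E/S(U)_{\mathbb R}$, and Lemma 5(c) gives $\Delta(y)\in S(U)_{\mathbb R}$.

The determinant of the $\iota$-component is an invariant quadratic form on the absolutely irreducible module $S(U)_{\mathbb R}$. It is therefore a multiple of the determinant of the 1-component. Since $\det\Delta^1(y)=0$, we get $\det\Delta^\iota(y)=0$ for every $\iota$. By Lemma 4(a), there is no embedding $\iota\ne1$. So (III) holds. ∎

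## 6. Twists in a link are holonomy

**Proposition 8.** *Let $\mathcal L$ be a link and $S=S(\mathcal L)$. Let $O$ be the set of points of $\widetilde M$ having a neighbourhood in which*
$$p(y')\in(1+S)\,p(y)\ \Longrightarrow\ y\text{ and }y'\text{ project to the same leaf of }M.$$
*Then $O$ is open, $G$-invariant and nonempty.*

*Proof.* Only nonemptiness needs proof.

*Step 1: a leaf that visits all the generators.* Choose a finite connected subgraph $\mathcal F\subset\mathcal L$ whose twist groups generate $S$. Choose a typical $w$ close to $\phi$, so that $w(b)>0$ for the finitely many $b\in B$ occurring in $\mathcal F$. On each line $\ell$ choose a vector $e_\ell$ with $w(e_\ell)>0$.

Fix $b\in B$. For large $K$, the vector
$$v_0=b+K\sum_{\ell\in\tau}e_\ell$$
is, for each system of $\mathcal F$, a strictly positive combination of the vectors $e_\ell$ of that system. So for each such system there is a linear section $\theta:\Lambda\to T_\sigma$ of $p$ for which adding $i\theta(v_0)$ increases all heights.

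By (∗), some path $x(t)$ in $\mathcal U(\mathcal F)_w$ meets a representative of every vertex of $\mathcal F$. Divide it into arcs lying in systems $U_1,\dots,U_n$ that represent all these vertices, with sections $\theta_1,\dots,\theta_n$. Put $u_0=\operatorname{Re}p(x(0))$. Replace the $j$-th arc by
$$x(t)+\theta_j\big(u_0+iK'v_0-p(x(t))\big).$$
The argument of $\theta_j$ lies in $\Lambda_{\mathbb C}$. For large $K'$ all heights stay positive, so this is a well-defined cylinder deformation.

The new arcs have constant absolute class $u_0+iK'v_0$. At a junction, the two new endpoints lie in one convex fibre of $\kappa$ for the horizontal system of the old junction point. Join them by a segment. We obtain a path in a single leaf, starting at a point $x_0\in U_1$ and visiting every $U_j$.

*Step 2: twisting the path.* Real twists of horizontal cylinders are defined for all time. So for any real $f\in\Lambda$, we can replace $u_0$ by $u_0+f$ in Step 1. This gives a leaf path starting at $x_f=x_0+\theta_1(f)$.

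Let $Z\in S(U_j)$, and let $g$ be a corresponding multitwist. Apply $g$ to a point of the $j$-th arc of the path for $f$. Compare the result with the corresponding point of the path for $f+Zw$. They have the same absolute class and lie in the same convex fibre of $\kappa$. Hence $gx_f$ and $x_{f+Zw}$ lie on the same leaf of $\widetilde M$.

*Step 3: perturbing.* If two points lie on one leaf of $\widetilde M$, then so do any two nearby points with equal absolute classes.

Choose generators $Z_1,\dots,Z_m$ of $S$ from the groups $S(U_j)$, and put $C=1+\sum\|Z_iw\|$. Write $y_f=y+\theta_1(f)$ for $y$ near $x_0$ and $f\in\Lambda_{\mathbb C}$. By Step 2 and compactness, there is $\epsilon>0$ with the following property. If $y$ is close to $x_0$, $\|\operatorname{Re}f\|\le C$ and $\|\operatorname{Im}f\|\le\epsilon$, then $y_f$ and $y_{f\pm Z_iw(y)}$ project to the same leaf.

Now let $y,y'$ be very close to $x_0$, with $p(y')-p(y)=Zw(y)$ and $Z=\sum n_iZ_i$. Join $0$ to $(n_i)$ by unit steps in $\mathbb Z^m$, staying within sup-distance 1 of the straight segment. Each step gives a vector $f$, which differs from a point of the short segment $[0,Zw(y)]$ by $\sum\epsilon_iZ_iw(y)$ with $|\epsilon_i|\le1$.

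Since $w(y)$ is nearly real, all these $f$ satisfy the two bounds. So $y$ and $y_{Zw(y)}$ project to the same leaf. The latter point lies in the same plaque as $y'$. Thus $x_0\in O$. ∎

## 7. Closed leaves

**Proposition 9.** *In case (IV), all leaves are closed and have finite volume.*

*Proof.* Let $\mathcal L$ be a component of $\mathcal G$. All its systems have the same $r$ lines. So it is a link for which $B$ is a point. Then $D=0$, and $\mathcal L$ is finite by Lemma 6. Put $S=S(\mathcal L)$ and $\mathcal U=\mathcal U(\mathcal L)$. By discreteness, $S(U)_{\mathbb R}=S_{\mathbb R}$ for every $U\in\mathcal L$.

Choose a generic $x\in\mathcal U$ with $w=w(x)$ typical. Almost every small real deformation of a point with real $w$ will do. Let $\widetilde L\subset\widetilde M$ be its leaf.

*The leaf stays in $\mathcal U$.* On $\widetilde L\cap\mathcal U$, the constant class $\operatorname{Im}p$ equals $\sum h_\gamma a_\gamma$, summed over the horizontal cylinders. The $a_\gamma$ range over a finite set, and the lines are independent. So each line carries a cylinder with bounded circumference and with height bounded below.

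Such cylinders survive at any limit point in $\widetilde L$. The horizontal system of the limit therefore spans $\Lambda$. It is refined by nearby horizontal systems in $\mathcal L$, so it belongs to $\mathcal L$. Hence $\widetilde L\subset\mathcal U_w$.

*Its image has finite volume.* At almost every point of $\widetilde L$, the space $R$ vanishes on all horizontal saddle connections. Then $R\subset T_\sigma$ for the horizontal system. The tangent space of $Y_w$ is $((R+T_\sigma)/T_\sigma)_{\mathbb C}=0$, so the variety $Y_w/\Gamma_U$ is finite.

Thus, up to a null set, $\widetilde L$ is covered by the $\Gamma_\Lambda$-translates of finitely many fibres $F=\kappa^{-1}(y)$. We may assume that each $F$ meets $\widetilde L$. It suffices to show that $F\cap\Gamma_\Lambda\widetilde L$ has finite volume modulo multitwists in $\sigma$.

By Lemma 5(a), $\Omega^\infty$ is constant on $\widetilde L$ and on $F$. So if $F$ meets $g\widetilde L$ with $g\in\Gamma_\Lambda$, then $Z_g\in S_{\mathbb R}$. These $Z_g$ lie in a lattice of $S_{\mathbb R}$ that contains $S(U)$ with finite index. Modulo multitwists, we therefore need only finitely many level sets of $p$ in $F$.

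Each level set is an open subset of a translate of $K_{\mathbb C}$, where
$$K=\Big\{m\in N_\sigma:\ \sum m_\gamma w(a_\gamma)a_\gamma=0\Big\}.$$
Since the lines are independent, $K$ is the kernel of $N_\sigma\to\operatorname{Sym}^2\Lambda$. By discreteness it is also the kernel of $N_\sigma\to E$, so it is rational. The real directions thus form a compact torus modulo multitwists. The heights are bounded by the area. So the volume is finite.

*All other leaves.* Rescale $x$ to area one. The $SL_2(\mathbb R)$-translates of $L_x$ have the same volume, and their union is dense in $M_1$. Leaf volume is lower semicontinuous, so every leaf has finite volume. A leaf of finite volume meets a small flow box in finitely many plaques, so it is closed. ∎

## 8. Non-closed leaves

**Proposition 10.** *In cases (I)–(III), the foliation of $M_1$ is ergodic. For every generic $x\in M_1$, the group $A(x)$ is not discrete, and $\overline{L_x}$ contains a neighbourhood of $x$ in $M_1^{A(x)}$.*

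Lift $x$ to $\widetilde M$, and put
$$p_0=p(x),\qquad V=\operatorname{span}(\operatorname{Re}p_0,\operatorname{Im}p_0),\qquad\mathfrak h=\operatorname{Sym}^2V^\perp.$$
Plaques near $x$ are parametrized by a neighbourhood of $p_0$ in
$$\mathcal X=\{u+iv\in W_{\mathbb C}:\langle u,v\rangle=1\}.$$
The group $Sp(W)$ is transitive on $\mathcal X$, and $\mathfrak h$ is the Lie algebra of the stabilizer of $p_0$.

We have $A(x)\neq\mathbb C$ exactly when $V$ contains a nonzero rational class. By (F2), this forces $k=\mathbb Q$. If $A(x)$ is discrete, then $x$ is a torus cover, so $k=\mathbb Q$ and $r=1$. This cannot happen in cases (I)–(III).

The next lemma is a version of the analysis of intermediate groups in [Ka].

**Lemma 11.** *Suppose $k=\mathbb Q$ and $r\ge2$. Let $\mathfrak l\subset\mathfrak{sp}(W)$ be a rational subalgebra containing $\mathfrak h$. Then the local orbit $\exp(\mathfrak l)p_0$ contains all plaques of $M_1^{A(x)}$ near $x$.*

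*Proof.* As an $\mathfrak h$-module, $\mathfrak{sp}(W)=\operatorname{Sym}^2V\oplus(V\otimes V^\perp)\oplus\mathfrak h$. Hence
$$\mathfrak l=\mathfrak a\oplus(V_1\otimes V^\perp)\oplus\mathfrak h$$
for some $\mathfrak a\subset\operatorname{Sym}^2V$ and $V_1\subset V$.

If $V_1=V$, taking brackets gives $\mathfrak l=\mathfrak{sp}(W)$.

If $V_1=\mathbb Rv_1$, then $\mathfrak l$ contains $\operatorname{Sym}^2(v_1^\perp)$, the stabilizer of $v_1$. The line $V_1$ is the only $\mathfrak l$-invariant line, so it is rational. Write $v_1=\lambda\circ p_0$ with $\lambda:\mathbb C\to\mathbb R$ real linear. Near $x$, the set $M_1^{A(x)}$ is given by $\lambda\circ p=v_1$. The stabilizer of $v_1$ is transitive on the corresponding subset of $\mathcal X$.

Suppose $V_1=0$. The traceless endomorphisms that are self-adjoint for the symplectic form and commute with $\mathfrak l$ then form a rational line. It is spanned by an integral endomorphism with eigenspaces $V$ and $V^\perp$. Its $\Gamma$-conjugates form a discrete set, so $\Gamma V$ is closed and discrete among symplectic planes. This contradicts the genericity of $x$. ∎

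**Lemma 12.** *Let $O\subset\widetilde M$ be nonempty, open and $G$-invariant. For generic $x$, the set $\{g\in\Gamma:x\in gO\}$ has the same Zariski closure as $\Gamma$ in $GL(\bigoplus W^\iota)$.*

*Proof.* For $y\in\widetilde M$, let $I_n(y)$ be the space of polynomials of degree at most $n$ that vanish on $\{g:y\in gO\}$. Finitely many $g$ determine it, so $I_n(y')\subset I_n(y)$ for $y'$ near $y$.

The set where $\dim I_n$ is minimal is thus open, and it is invariant under $G$ and $\Gamma$. It contains all generic points, so it is connected by (F1). On this set $I_n$ is locally constant, hence constant. So $I_n(x)$ is invariant under left translation by $\Gamma$, for every $n$. Since $\{g:x\in gO\}$ is nonempty, the lemma follows. ∎

### Proof of Proposition 10 in cases (I) and (II)

Take the link given by the case, with twist group $S$, and let $O$ be the set from Proposition 8. Let $F$ be the real span of $S$ in $\operatorname{Sym}^2\Lambda\subset\mathfrak{sp}(W)$.

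For $q\in\mathcal X$, put $\mathfrak k(q)=\{Z\in F:Zq=0\}$. Let $\mathfrak s(q)$ be the identity component of the closure of $S+\mathfrak k(q)$. By Kronecker's theorem,
$$\mathfrak s(q)=\bigcap\{\ker\chi:\ \chi\in F^*,\ \chi(S)\subset\mathbb Z,\ \chi(\mathfrak k(q))=0\}.\tag{3}$$
Only countably many $\chi$ are integral on $S$. Call $q$ *regular* if $\dim\mathfrak k(q)$ is minimal. Put
$$\mathfrak s_g(q)=g\,\mathfrak s(g^{-1}q)\,g^{-1},\qquad\mathcal P=\{g\in\Gamma:\ x\in gO,\ g^{-1}p_0\text{ is regular}\}.$$
By Lemma 12 and (F3), $\mathcal P$ is Zariski dense in $Sp(W)$, and in $Sp(W)\times Sp(W^\iota)$ for $\iota\ne1$.

Let $\mathfrak l$ be the Lie algebra generated by the $\mathfrak s_g(p_0)$ with $g\in\mathcal P$. Let $C\subset\mathcal X$ be the set of plaques near $x$ that lie in $\overline{L_x}$.

*Step 1: $C$ contains the local orbit $\exp(\mathfrak l)p_0$.* Let $g\in\mathcal P$. By Proposition 8 and the closedness of $C$,
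$$q\in C\text{ near }p_0,\quad Z\in\mathfrak s_g(q)\text{ small}\quad\Longrightarrow\quad e^Zq=(1+Z)q\in C.\tag{4}$$

Let $q(t)$ be a real-analytic family in $C$, with several parameters and $q(0)=p_0$. By regularity, $\mathfrak k(g^{-1}q(t))$ varies analytically near $t=0$. A form $\chi$ that does not vanish on it at $t=0$ vanishes on it only for $t$ in a proper analytic subset. So (3) gives $\mathfrak s_g(q(t))\supset\mathfrak s_g(p_0)$ for almost every $t$.

By (4) and closedness, $e^{t'Z}q(t)\in C$ for each $Z\in\mathfrak s_g(p_0)$ and all small $t,t'$. By induction,
$$e^{t_nZ_n}\cdots e^{t_1Z_1}p_0\in C$$
for any fixed $Z_i\in\mathfrak s_{g_i}(p_0)$ with $g_i\in\mathcal P$, and all small $t_i$. By Chow's accessibility theorem, a suitable such product covers a neighbourhood of the identity in the group with Lie algebra $\mathfrak l$.

*Step 2: $\mathfrak l$ in case (I).* Every $\mathfrak s(q)$ contains the identity component $\mathfrak s_0\ne0$ of $\overline S$. The conjugates of $\mathfrak s_0$ by $\mathcal P$ span a nonzero ideal, so $\mathfrak l=\mathfrak{sp}(W)$.

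*Step 3: $\mathfrak l$ in case (II).* Now $S$ is a lattice in $F$. By (3), each $\mathfrak s(q)$ is spanned by elements of $S$. So $\mathfrak l$ is defined over $k$.

Suppose $k=\mathbb Q$. The space $\mathfrak s_g(p_0)$ contains $\operatorname{Sym}^2(g\Pi\cap V^\perp)$, which is nonzero because $\dim\Pi\ge3$. Suppose a quadratic form on $V^\perp$ vanishes on $g\Pi\cap V^\perp$ for all $g\in\mathcal P$. By Zariski density, it does so for all $g\in Sp(W)$ with $g\Pi$ transverse to $V^\perp$. Since $Sp(V^\perp)$ is transitive on nonzero vectors, the form is zero. Hence $\mathfrak l\supset\mathfrak h$, and Lemma 11 applies.

Suppose $k\ne\mathbb Q$, and fix $\iota\ne1$. Extend Galois conjugation on the lattice $S$ to a linear map $J:F\to\mathfrak{sp}(W^\iota)$. Then
$$\mathfrak l^\iota\supset g'\,J\big(\mathfrak k(g^{-1}p_0)\big)\,g'^{-1}$$
whenever $(g,g')\in Sp(W)\times Sp(W^\iota)$ comes from $\mathcal P$. By Zariski density, this holds for all $(g,g')$ with $g^{-1}p_0$ regular.

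The space $\mathfrak k(q)$ contains $c^2$ for each $c\in\Pi$ with $\langle q,c\rangle=0$. As $q$ ranges over a nonempty open set, these $c$ fill an open subset of $\Pi$. Consequently:

> **(∗∗)** The spaces $\mathfrak k(q)$, for $q$ in any nonempty open set, span a space containing $\operatorname{Sym}^2\Pi$.

The map $J$ is nonzero on $\operatorname{Sym}^2\Pi$, because $S\cap\operatorname{Sym}^2\Pi\ne0$. So $\mathfrak l^\iota$ contains a nonzero ideal, and $\mathfrak l=\mathfrak{sp}(W)$.

This proves the assertion about $\overline{L_x}$.

*Step 4: ergodicity.* In case (II), put $\mathfrak s_0=\operatorname{Sym}^2\Pi$. In both cases $\mathfrak s(q)\supset\mathfrak s_0$ for almost every $q$. In case (II) this follows from (3), (∗∗) and analyticity.

Let $f$ be the indicator function of a measurable union of leaves, viewed on $\mathcal X$ near $p_0$. Let $g\in\mathcal P$. On each affine space $q+gFg^{-1}q$, Proposition 8 shows that $f$ is locally invariant under the translations $gSg^{-1}q$. Translation is continuous in $L^1_{\rm loc}$. So $f$ is annihilated, as a distribution, by the vector fields in $g\mathfrak s_0g^{-1}$.

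These vector fields span $\mathfrak{sp}(W)$. Thus $f$ is almost everywhere constant near each generic point. The generic points form a connected set of full measure, so the foliation is ergodic. ∎

### Proof of Proposition 10 in case (III)

Here we transfer Ratner's theorem, as in [Mc, CDF]. Let $\mathcal A$ be the five-dimensional space of pairs consisting of a polarized Hodge structure on $W$ and a nonzero class $\eta\in W^{1,0}$. It is foliated by the fibres of $\eta$, which are upper half-planes.

Let $\Gamma_{\mathbb Z}\subset Sp(W)$ be the stabilizer of the integral lattice. Taking the abelian subvariety of the Jacobian defined by $W$, with its 1-form, gives an algebraic map $\Phi:M\to\mathcal A/\Gamma_{\mathbb Z}$. It sends leaves into leaves.

*The map $\Phi$ is dominant.* Take a system with three lines and a typical $w$. Its twist group spans $\operatorname{Sym}^2\Lambda$. So there is $m\in N_\sigma$ with $Z=\sum m_\gamma a_\gamma^2\ne0$ and $Zw=0$. Twisting in the direction $m$ is tangent to a leaf. By (1), the derivative of $\Omega$ in this direction tends to $Z$ as the heights grow. Since $p$ is a submersion, $\Phi$ has rank five somewhere.

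*Leaves map onto leaves.* Over a dense Zariski open set $\mathcal A^\circ$, the map $\Phi$ is a locally trivial fibration whose fibres have a finite number $d$ of components. A leaf that meets $\mathcal A^\circ$ does so in the complement of a discrete set, which is connected. A path in it lifts to a path with constant absolute periods. So a leaf of $M$ that meets $\Phi^{-1}(\mathcal A^\circ)$ covers the whole of the corresponding leaf in $\mathcal A^\circ$.

*Leaf closures.* After moving $x$ by $SL_2(\mathbb R)$, assume $\Phi(x)\in\mathcal A^\circ$. Apply Ratner's orbit closure theorem [Ra] to $Sp(V^\perp)$, together with the rationality of the resulting group [Sh]. It shows that $\overline{\Gamma_{\mathbb Z}p_0}$ contains $\exp(\mathfrak l)p_0$ for a rational subalgebra $\mathfrak l\supset\mathfrak h$. By Lemma 11, $\Phi(L_x)$ is dense near $\Phi(x)$ among the area-one pairs with periods in $A(x)$.

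The preimage of a small ball about $\Phi(x)$ has $d$ components, and $L_x$ meets each of them in a union of fibres. If a finite union of closed sets has interior, one of them does. So $\overline{L_x}$ has nonempty interior in $M_1^{A(x)}$. This interior is a union of leaves and meets $L_x$, so it contains $x$.

*Ergodicity.* By Moore's theorem, $\Gamma_{\mathbb Z}$ acts ergodically on $\mathcal X$. So a union of leaves of positive measure contains a component of almost every area-one fibre of $\Phi$. There are therefore at most $d$ ergodic components. The connected group $SL_2(\mathbb R)$ preserves each of them, so by (F1) there is only one. ∎

## 9. Proofs of the main results

**Proof of Theorem A.** In case (IV), Proposition 9 gives (a). Otherwise Proposition 10 applies, and it remains to make its conclusion global.

Let $x\in M_1$ be generic, put $A=A(x)$, and let $\mathcal C$ be the component of $M_1^A$ containing $x$. Call $y\in\mathcal C$ *good* if it is generic and $A(y)$ has the same identity component as $A$. For good $y$, Proposition 10 says that $\overline{L_y}$ contains a neighbourhood of $y$ in $\mathcal C$.

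The points that are not good lie in countably many submanifolds of $\mathcal C$ of codimension at least two:

* Suppose $A=\mathbb C$. Proper invariant subvarieties have real codimension at least two. A generic $y$ with $A(y)\neq\mathbb C$ can occur only if $k=\mathbb Q$ and $r\ge2$. The condition that its plane $V$ contain a given rational class has codimension $2r-2$.
* Suppose $A\cong\mathbb R\times\mathbb Z$. Then every generic point of $\mathcal C$ is good. A proper $\widetilde N\subset\widetilde M$, with data $T',W',R'$, meets $\mathcal C$ in codimension
$$(\dim T-\dim T')+(\dim R-\dim R').$$
This is positive, and it is even because $W$ and $W'$ are symplectic.

So the good points form a connected dense subset of $\mathcal C$.

Let $y$ be good, and let $y'$ be a good point in the interior of $\overline{L_y}$ in $\mathcal C$. Then $\overline{L_{y'}}\subset\overline{L_y}$. Also $\overline{L_{y'}}$ contains a neighbourhood of $y'$, which meets $L_y$. Hence the two closures are equal.

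Thus $\overline{L_y}$ is locally constant on good points, and so it is constant. Therefore $\overline{L_x}=\mathcal C$, which is (b). The two alternatives exclude each other, since in (b) almost every leaf is dense. ∎

**Proof of Theorem B.** Lift $L$ to a leaf $\widetilde L\subset\widetilde M$. By (F1), each $y\in\widetilde L$ is generic in one of countably many submanifolds $\widetilde N_y\subset\widetilde M$. One of these, $\widetilde N$, meets $\widetilde L$ in a set of positive measure. By analyticity it contains $\widetilde L$.

Since $\widetilde L\subset\widetilde N\subset\widetilde M$, the set $\widetilde L$ is a leaf of $\widetilde N$. It passes through a generic point of $\widetilde N$, and the image of $\widetilde N$ in $\mathcal H$ is $\overline{GL}$. Apply Theorem A to $N$ and push forward by the proper map $N\to\mathcal H$. ∎

**Proof of Corollary C.** The component $M$ has a dense leaf [Wi2], so it satisfies (b). Its rank is at least 3. By [EFW, Theorem 1.5], its proper invariant subvarieties, other than loci of torus covers, lie in a finite union of proper invariant subvarieties.

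A point $x$ outside this union is generic or has a lattice of periods. In the first case, apply Theorem A. In the second, the components of the closed set $M_1^{A(x)}$ are leaves. ∎
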